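\documentclass[12pt]{article}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\g}{{\bf g}}
\newcommand{\h}{{\bf h}}
\newcommand{\K}{{\bf K}}
\newcommand{\m}{{\bf m}}
\newcommand{\e}{{\bf e}}
\newcommand{\pa}{\partial}
\newcommand{\R}{\mathbb R}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cN}{\mathcal N}
\newcommand{\cV}{\mathcal V}
\newcommand{\lap}{\lessapprox}

\begin{document}
\title{On the Well-Posedness of the Vacuum Einstein Equations\\ near the Scaling Exponent in High Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
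In the harmonic gauge, the vacuum Einstein equations in $1+n$ dimensions form a system of quasi-linear wave equations with scaling exponent $\frac n2$. Energy estimates give local well-posedness in $H^s$ for $s>\frac n2+1$. Strichartz estimates can lower this at most to $\frac{n+1}2$, and for $n=3$ that exponent is sharp in this gauge.

We show that $\frac{n+1}2$ is not the threshold in high dimensions. There is an absolute constant $C_0$ such that, for large $n$, the Cauchy problem is locally well-posed for $s\geq\frac n2+\frac{C_0}{\sqrt n}$. So the gap to the scaling exponent tends to zero as the dimension grows. The data may be large, no symmetry is assumed, and data and solution lie in the same weighted Sobolev spaces. The proof uses no null condition and applies to every system $g^{\alpha\beta}(u)\pa_\alpha\pa_\beta u=q(u)(\pa u,\pa u)$.
\end{abstract}

\section{Introduction}

We study the Cauchy problem for the vacuum Einstein equations
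\begin{equation}\label{eq:vac}
{\bf R}_{\alpha\beta}(\g)=0,\qquad \alpha,\beta=0,\dots,n,
\end{equation}
with rough initial data. The data are a Riemannian metric $\h$ and a symmetric tensor $\K$ on $\R^n$ which obey the constraint equations
\begin{equation}\label{eq:con}
R(\h)-|\K|^2+({\rm Tr}_\h\K)^2=0,\qquad {\rm div}_\h\K-d\,{\rm Tr}_\h\K=0 .
\end{equation}
At $t=0$ one prescribes
\begin{equation}\label{eq:data}
\g_{00}=-1,\quad \g_{0a}=0,\quad \g_{ab}=\h_{ab},\quad \pa_t\g_{ab}=-2\K_{ab},
\end{equation}
and chooses $\pa_t\g_{0\alpha}$ so that $F^\mu=\g^{\alpha\beta}\Gamma^\mu_{\alpha\beta}$ vanishes. In the {\it harmonic gauge} $F^\mu=0$, equations (\ref{eq:vac}) become the {\it reduced Einstein equations}. For the unknown $u=\g-\m$, where $\m$ is the Minkowski metric, these have the form
\begin{equation}\label{eq:qlw}
g^{\alpha\beta}(u)\pa_\alpha\pa_\beta u=q^{\alpha\beta}(u)(\pa_\alpha u,\pa_\beta u).
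\end{equation}
We consider (\ref{eq:qlw}) in general. Thus $u$ takes values in a neighborhood $\mathcal O$ of the origin in $\R^k$, the functions $g$ and $q$ are smooth on $\mathcal O$, each $q^{\alpha\beta}(u)$ is a bilinear map, and $g(u)$ is Lorentzian with $g^{00}<0$. We write $u[t]=(u(t),\pa_tu(t))$.

The system is invariant under dilations, and so is the norm of $\dot H^{n/2}\times\dot H^{n/2-1}$. For $s\leq\frac n2$ a metric of class $H^s$ need not even be bounded. The basic question of the local theory is how close to $\frac n2$ one can get.

\subsection{Existence for the evolution equations}

The classical answer is due to Hughes, Kato and Marsden \cite{HKM}.

\medskip\noindent{\bf Theorem A.} {\it The system (\ref{eq:qlw}) is locally well-posed in $H^s\times H^{s-1}$ for $s>\frac n2+1$.}
\medskip

Bahouri and Chemin \cite{BC1} and Tataru lowered this exponent by means of Strichartz estimates. The best general results are those of Tataru \cite{T3} and of Smith and Tataru \cite{ST}.

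\medskip\noindent{\bf Theorem B.} {\it The system (\ref{eq:qlw}) has a unique local solution with $\pa u\in L^2_tL^\infty_x$ for data in $H^s\times H^{s-1}$, provided that $s>\frac{n+1}2+\frac16$ and $n\geq3$, or $s>\frac{n+1}2$ and $n=3,4,5$.}
\medskip

For the Einstein equations with $n=3$, the range $s>2$ was also obtained by Klainerman and Rodnianski \cite{KR} and by Q.~Wang \cite{QW}. Below $\frac{n+1}2$ the bound $\pa u\in L^2_tL^\infty_x$ fails even for free waves. When $n=3$, well-posedness fails at $s=2$, both for general systems \cite{L} and for the Einstein equations in the harmonic gauge \cite{EL}.

The results known to us which reach or pass $\frac{n+1}2$ for quasi-linear equations use additional structure. Klainerman, Rodnianski and Szeftel \cite{KRS} reach $s=2$ for (\ref{eq:vac}) with $n=3$, through a null structure in another gauge. Ai, Ifrim and Tataru \cite{AIT} gain a quarter of a derivative for the time-like minimal surface equation with $n\geq3$, again through a null condition. Bahouri and Chemin \cite{BC2} treat a cubic model, and C.~Wang \cite{CW} reaches $s>\frac n2$ for radial solutions. For the {\it semi-linear} equation $\Box u=|\nabla u|^2$ in five space dimensions, Tataru \cite{T5} proved well-posedness above the scaling exponent without any null condition. The problem of finding the threshold for the Einstein equations is discussed in \cite{KRS,LM}.

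\subsection{Weighted Sobolev spaces}

Asymptotically flat solutions of (\ref{eq:con}) are naturally found in weighted spaces. Let $\psi_j$, $j\geq0$, be smooth dyadic cut-offs. For $j\geq1$ the function $\psi_j$ equals one on $2^{j-3}\leq|x|\leq2^{j+2}$ and is supported in $2^{j-4}\leq|x|\leq2^{j+3}$, while $\psi_0$ equals one on $|x|\leq4$ and has compact support. Put
\begin{equation}\label{eq:weighted}
\|f\|_{H_{s,\delta}}^2=\sum_j2^{(n+2\delta)j}\|(\psi_jf)(2^j\,\cdot)\|_{H^s}^2,\qquad
X_{s,\delta}=H_{s,\delta}\times H_{s-1,\delta+1}.
\end{equation}
Karp \cite{Karp} showed that the evolution can be carried out in these spaces. His index $s$ is our $s-1$.

\medskip\noindent{\bf Theorem C.} {\it Let $n=3$, $s>\frac52$ and $-\frac32<\delta<-\frac12$. Vacuum data with $(\h-\e,\K)\in X_{s,\delta}$, where $\e$ is the Euclidean metric, have a development with $(\g-\m,\pa_t\g)\in C([0,T],X_{s,\delta})$.}

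\subsection{The main result}

\begin{thm}[Quasi-linear wave systems]\label{thm:qlw}
There is an absolute constant $C_0$ with the following property. Let
\begin{equation}\label{eq:range}
n\geq4C_0^2,\qquad \frac n2+\frac{C_0}{\sqrt n}\leq s<\frac n2+1,\qquad \delta>-\frac n2 .
\end{equation}
For every $B>0$ and every compact set $\mathcal K\subset\mathcal O$ there are $T,C>0$ such that the following hold for data with $\|u[0]\|_{X_{s,\delta}}\leq B$ and $u(0,\R^n)\subset\mathcal K$.
\begin{itemize}
\item[{\rm(i)}] Smooth data give a smooth solution of (\ref{eq:qlw}) on $[-T,T]$, and
\[
\sup_{|t|\leq T}\|u[t]\|_{X_{s,\delta}}\leq C\|u[0]\|_{X_{s,\delta}} .
\]
\item[{\rm(ii)}] All such data give a solution with $u[\cdot]\in C([-T,T],X_{s,\delta})$ which obeys the same bound. It is the unique limit of smooth solutions, and it depends continuously on the data in these norms.
\end{itemize}
\end{thm}

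\begin{thm}[Vacuum Einstein equations]\label{thm:main}
Assume (\ref{eq:range}). Let $(\h,\K)$ solve (\ref{eq:con}), with $\|(\h-\e,\K)\|_{X_{s,\delta}}\leq B$ and $\h\geq B^{-1}\e$. Then there are $T,C>0$, depending only on $n,s,\delta,B$, and a solution $\g$ of (\ref{eq:vac}) and (\ref{eq:data}) in the harmonic gauge, such that $(\g-\m,\pa_t\g)\in C([-T,T],X_{s,\delta})$ and
\[
\sup_{|t|\leq T}\|(\g-\m,\pa_t\g)(t)\|_{X_{s,\delta}}\leq C\|(\h-\e,\K)\|_{X_{s,\delta}} .
\]
This solution is the unique limit of smooth solutions of the reduced equations. It depends continuously on $(\h,\K)$, and it is smooth if they are.
\end{thm}

The gain over Theorem B tends to $\frac23$ of a derivative as $n\to\infty$. No larger limiting gain is compatible with a bounded metric.

\begin{rem}[Scope]
The constant $C_0$ given by the proof is large, and we do not compute it. The theorems say nothing about $n=3$, where their analogue is false \cite{L,EL}. We do not reach every $s>\frac n2$ in a fixed dimension, and we claim uniqueness only among limits of smooth solutions.
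\end{rem}

We describe the idea. Let $s=\frac n2+2\sigma$, and let $u_M$ be the part of $u$ at frequency $M$. The best one can expect is $\|u_M\|_{L^2_tL^\infty_x}\lesssim M^{-\frac12-\sigma}$. This does not control the term $\int\pa u_M\,\pa v\,\pa v$ in the energy identity for a wave $v$, but it does control $M\int\|u_M\|_{L^\infty}^2dt$. A normal form turns the first expression into the second, except when the two waves are nearly parallel. In high dimensions, Bernstein's inequality makes the nearly parallel part negligible, and this replaces the null condition. The normal form produces new terms of the original type at higher frequencies, and we absorb them by a recursion. The resulting estimate also shows that a wave almost keeps its direction for a short time. In high dimensions this weak information is enough for an almost lossless dispersive estimate.

Normal forms go back to Shatah \cite{Sh}. Their use to replace $\pa u\in L^1L^\infty$ by half a derivative in $L^2L^\infty$ is the main idea of \cite{AIT}. Angular gains in high dimensions were used for semi-linear problems by Tataru \cite{T5} and by Rodnianski and Tao \cite{RT}. Frequency dependent time intervals come from \cite{BC1,T3}, and frequency envelopes from \cite{Tao}.

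The paper is organized as follows. Section \ref{sec:spaces} introduces the norms. Section \ref{sec:para} reduces the equations to paradifferential form. Sections \ref{sec:energy} and \ref{sec:disp} contain the energy estimates and the dispersive estimate. Section \ref{sec:local} proves well-posedness for small data, and Section \ref{sec:proof} proves the two theorems.

\section{Function spaces and control of the coefficients}\label{sec:spaces}

Until Section \ref{sec:proof} we assume $g(0)=\m$ and consider small solutions. As in \cite{ST}, we make the problem global in time. Take $\vartheta\in C_0^\infty(-2,2)$ equal to one on $[-1,1]$, and replace $g$ by $\m+\vartheta(t)(g-\m)$ and $q$ by $\vartheta(t)q$. The system becomes
\begin{equation}\label{eq:N}
\cN(u):=g^{\alpha\beta}(t,u)\pa_\alpha\pa_\beta u-q^{\alpha\beta}(t,u)(\pa_\alpha u,\pa_\beta u)=0 .
\end{equation}

\subsection{Parameters and notation}

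Let $0<\sigma\leq\frac14$ and $\frac n2+2\sigma\leq s<\frac n2+1$. With a large absolute constant $C_1$ we set
\begin{equation}\label{eq:par}
\kappa=\frac\sigma{C_1},\qquad \nu=\frac{\kappa^2}{400},\qquad \gamma=\frac\nu{100},\qquad\text{and we assume}\quad\gamma n\geq100 .
\end{equation}
The last condition reads $\sigma\geq\frac12C_0n^{-1/2}$, and this defines $C_0$.

Constants in $\lesssim$ may depend on $n,s,\sigma$ and on the nonlinearities. The symbol $O(\kappa)$ denotes a multiple of $\kappa$ by an {\it absolute} constant. Finitely many such constants occur, and $C_1$ is chosen so that each of these multiples is below $\sigma/20$. We write $X\lap Y$ for $X\lesssim M^{O(\kappa)}Y$, where $M$ is the frequency being estimated. The letter $A$ denotes an exponent which may be taken as large as we please, depending on $n$. An error is {\it negligible} if it gains the tenth power of the frequency. Errors from tails of kernels gain the power $A$.

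Put $d=n+1$. Points of $\R^d$ are $x=(t,x')$, and $\pa$ denotes all $d$ derivatives. Frequencies $M,N$ are dyadic. We let $S_N$, $N\geq1$, be the Littlewood--Paley projections in {\it space-time}, and we write $v_N=S_Nv$ and $S_{\leq K}=\sum_{N\leq K}S_N$. Let $E=L^\infty_tL^2_{x'}$ and
\[
\|v\|_{(N)}=\|v_N\|_E\quad(N\geq2),\qquad \|v\|_{(1)}=\|\pa v_1\|_E+\|v_1(0)\|_{L^2}.
\]
A priori estimates are applied to {\it smooth} functions. By this we mean that all derivatives of positive order lie in $E$ and that $v(0)\in L^2$.

For $M\geq2$ let $R_M=M^{\nu-1}$, and for $p\in\R^d$ put
\[
W_p(x)=\la(x-p)/R_M\ra,\qquad \|v\|_p=\|W_p^{-A}v\|_{L^2(\R^d)}.
\]
The exponent in $\|\cdot\|_p$ may drop from one line to the next, but it stays above $2d$. Fix a real Schwartz function $\chi$ with $\int\chi^2=1$ whose Fourier transform is supported in the unit ball, and let $\chi_p(x)=\chi((x-p)/R_M)$. By Poisson's formula, $\sum_p\chi_p^2=1$. Sums over $p$ are always taken over the lattice $R_M\mathbb Z^d$.

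An {\it average} is an integral against a complex measure of mass $\lesssim1$. We use three elementary facts.

\begin{itemize}
\item[(F1)] A bump multiplier at scale $\lambda$ is an average of translations $v\mapsto v(\cdot+y)$, with density $\lesssim\lambda^d\la\lambda y\ra^{-A}$. Discarding $|y|>M^c/\lambda$, $c>0$, costs $O(M^{-A})$. In particular, if $v$ has frequency $\lesssim N$, then $N^{-j}\pa^jv$ is an average of translates of $v$.
\item[(F2)] If $|\pa^\alpha m|\lesssim R_M^{|\alpha|}$ for all $\alpha$, then $\|W_p^A\chi_p\,m(D)v\|_{L^2}\lesssim\|v\|_p$. To see this, write $v=W_p^{2k}(W_p^{-2k}v)$ and commute the polynomial $W_p^{2k}$ through $m(D)$.
\item[(F3)] Let $v$ have frequency $\lesssim N$, and let $|y_p|\leq\ell$, where $N^{-1}\leq\ell\lesssim R_M$. By Bernstein's inequality in $t$,
\[
\sum_p\|W_p^{-A}v(\cdot+y_p)\|_{L^2(\{t\}\times\R^n)}^2\lesssim N\ell\,\|v\|_E^2\qquad\text{for every }t.
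\]
\end{itemize}

\subsection{Admissible functions}

We measure $u_M$ in $L^2$ on balls slightly larger than a wavelength:
\begin{align*}
a_M(t)&=M^{d/2}\sup_{p^0=t}\big\|\la M^{1-2\nu}(\cdot-p)\ra^{-d}u_M\big\|_{L^2(\R^d)},\\
c_M(t)&=M^{-1}+\sum_{M'\geq2}\min\Big(1,\frac{M'}M\Big)\sup_{t'}\Big\la\frac{t-t'}{R_M}\Big\ra^{-1}a_{M'}(t').
\end{align*}
Let $g_p=g(p^0,u(p))$, and let $\Box_p=g_p^{\alpha\beta}\pa_\alpha\pa_\beta$ be the operator with coefficients frozen at $p$.

\begin{defn}[Admissible functions]
A smooth function $u$ is {\it admissible} if, for all $N\geq1$ and $M\geq2$,
\begin{align}
&\|u\|_{(N)}\leq\epsilon N^{-s},\tag{H1}\\
&\|a_M\|_{L^2(-4,4)}\leq M^{-\frac12-\sigma},\tag{H2}\\
&M^{d/2}\|\Box_pu_M\|_p\lap M^2c_M(p^0)^2\qquad(|p^0|\leq3).\tag{H3}
\end{align}
Here $\epsilon$ is a small constant, which is chosen last.
\end{defn}

\begin{lem}[Properties of $c_M$]\label{lem:c}
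Assume {\rm(H1)} and {\rm(H2)}. Then
\begin{gather}
\|c_M\|_{L^\infty}\lesssim M^{-\sigma},\quad \|c_M\|_{L^2(-3,3)}\lap M^{-\frac12-\sigma},\quad c_M(t')\lesssim\Big\la\frac{t-t'}{R_M}\Big\ra c_M(t),\label{eq:c1}\\
\sum_{M'\geq2}\min\Big(1,\frac{M'}M\Big)\frac{|\pa^ju_{M'}(x)|}{M'^j}\lesssim c_M(t),\qquad M^{d/2}\|u_M\|_p\lesssim c_M(p^0),\label{eq:c2}\\
|S_{\leq K}u(x)-u(p)|\lap c_M(p^0)W_p(x)^2\qquad\text{if }K\geq M^{1-2\kappa}.\label{eq:c3}
\end{gather}
\end{lem}

\begin{proof}
By (H1), $a_M\lesssim M^{\nu-2\sigma}$. This gives the first bound in (\ref{eq:c1}), and the third is clear. The function $a_{M'}$ is essentially constant on intervals of length $M'^{2\nu-1}$. Bound the supremum in $c_M$ by the $\ell^2$ sum over such intervals. Then the times $|t'|\leq\frac72$ give a function whose $L^2(-3,3)$ norm is
\[
\lesssim\max(1,R_MM'^{1-2\nu})^{1/2}M'^{-\frac12-\sigma},
\]
and the other times give $O(R_MM'^{-\sigma})$. Summing over $M'$ proves the second bound.

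Bernstein's inequality gives $|\pa^ju_{M'}|\lesssim M'^ja_{M'}(t)$, and (\ref{eq:c2}) follows. For (\ref{eq:c3}), use the mean value theorem on the frequencies $M'\leq M$, and the pointwise bound on the frequencies $M'>\min(M,K)$.
\end{proof}

If $u$ is admissible, then (H1), (H3) and Lemma \ref{lem:c} also hold for $S_{\leq K_0}u$, with the same $c_M$ and uniformly in $K_0$. Indeed, its dyadic pieces are averages of translates of the $u_M$ and vanish for $M>4K_0$. For $M\leq4K_0$ the frozen metric changes by $O(c_M)$. These are the only properties used in the linear estimates below, so we count such truncations as admissible.

\begin{defn}[$M$-terms]
An {\it $M$-term in $v$ of reach $\ell$} is an average of expressions
\[
a(x)\,u_M(x+z)\,v(x+y),\qquad |z|\leq\tfrac12R_M,\quad|y|\leq\ell,
\]
where the components of $u_M$ and $v$ may be contracted in any way. The coefficient $a$ is {\it slow}: it vanishes for $|t|\geq\frac52$ and has the form $\omega(t)b$. Here $b$ is a smooth function of $t$ and of translates, by $O(R_M)$, of truncations $S_{\leq K}u$ with $K\geq M^{1-2\kappa}$. The factor $\omega$ is a product of translates, by $O(R_M)$, of boundedly many fixed cut-offs of bounded variation.
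\end{defn}

Let $\mu$ be the sum of the variation measures of these cut-offs, and put $o_M(t)=c_M(t)+\int\la(t-t')/R_M\ra^{-2}d\mu(t')$. By Lemma \ref{lem:c},
\begin{equation}\label{eq:slow}
|a|\lesssim1,\qquad |a(x)-a(p)|\lap o_M(p^0)W_p(x)^2,\qquad \int_{-3}^3o_Mc_M\,dt\lap M^{-1-\sigma}.
\end{equation}
Since $a(p)=0$ for $|p^0|\geq\frac52$, only lattice points with $|p^0|\leq\frac52$ will matter. Integrals of $c_M$ are taken over $(-3,3)$. What lies outside this interval is negligible and decays rapidly in $t$.

\section{Reduction to a paradifferential system}\label{sec:para}

We consider linear operators
\begin{equation}\label{eq:P}
\cP=g^{\alpha\beta}(t,u)\pa_\alpha\pa_\beta+(b_0+b_1\pa u)\pa+b_2+b_3\pa u+b_4\,\pa u\,\pa u+b_5\pa^2u .
\end{equation}
The $b_i$ are smooth matrix functions of $(t,u)$ which vanish for $|t|\geq2$, and $b_0,b_2$ also vanish at $u=0$. This class contains the linearization $D\cN(u)$ and is closed under formal adjoints.

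Given a large $N$, put $K=N^{1-\kappa}$ and $u^\flat=S_{\leq K}u$. Let $\cP_N$ be $\cP$ with $u^\flat$ in place of $u$, and let
\[
\Box^N=\pa_\alpha\, g^{\alpha\beta}(t,u^\flat)\,\pa_\beta .
\]
The coefficients of $\cP_N$ are smooth at scale $K^{-1}$. So they have frequency $\leq N^{1-\kappa/2}$, up to $O(N^{-A})$.

We treat two cases together. In both, $e_N$ is a positive sequence with $\|v\|_{(N)}\leq e_N$.
\begin{itemize}
\item[(L)] $\cP v=f$, $\ \|S_Nf\|_{L^1L^2}\leq Ne_N$, and $2^{-9}\leq e_{2N}/e_N\leq2^9$.
\item[(N)] $v=u$ solves (\ref{eq:N}), $\ \cP=D\cN(u)$, $\ f=0$, and $2^{-3}\leq2^se_{2N}/e_N\leq2^3$.
\end{itemize}
In this section $\Pi$ is any bump multiplier at scale $N$ supported in $N/100\leq|\xi|\leq100N$.

\subsection{Paralinearization}

\begin{lem}[Paralinearization]\label{lem:para}
Assume {\rm(H1)}, {\rm(H2)}, and {\rm(L)} or {\rm(N)}. For large $N$,
\begin{equation}\label{eq:para}
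\Pi\cP_Nv=\Pi(f+\mathcal B)+\mathcal F,\qquad\|\mathcal F\|_{L^1L^2}\lap N^{1-\sigma}e_N .
\end{equation}
Here $\mathcal B$ is $N^{2+O(\kappa)}$ times a sum of $M$-terms in $v_{N'}$ of reach $R_M$, with
\[
K<M\leq N'^{1+5\gamma},\qquad N^{1-\gamma}\leq N'\leq N^{1+\gamma},\qquad e_{N'}\lap e_N .
\]
Moreover,
\begin{equation}\label{eq:mod}
\|\Box^Nv_N\|_{L^2L^2}\lesssim N^{3/2}e_N,\qquad\|S_N\Box v\|_E\lesssim(\epsilon+N^{-\sigma/2})N^2e_N\ \text{ if }f=0 .
\end{equation}
In case {\rm(N)}, the function $u$ satisfies {\rm(H3)}.
\end{lem}

\begin{proof}
By (\ref{eq:c2}), each factor $\pa^ju^\flat$ with $j\geq1$ is $\lap N^jc_N(t)$. The same holds for each factor $\pa^j(S_{\leq N'}u-u^\flat)$ with $j\geq0$ and $N'\leq N^{1+3\gamma}$. A term which contains two such factors and a factor $v_{N'}$ with $e_{N'}\lap e_N$, and which has at most two derivatives in all, has $L^2$ norm $\lap N^2c_N(t)^2e_N$. By (\ref{eq:c1}) it may be put in $\mathcal F$. We call such terms {\it cubic}.

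{\it Case} (L). We examine $\Pi(\cP-\cP_N)v_{N'}$. By Moser's inequality, the part at frequency $M$ of the coefficient of $\pa^j$ in $\cP-\Box$ has $E$-norm $\lesssim\epsilon M^{2-j-s}$, and likewise for $\cP_N$.

If $N'<N^{1-\gamma}$, the coefficient has frequency $\sim N$. We put $v_{N'}$ in $L^\infty$ and obtain the bound $N^2(N'/N)^{n/2}e_{N'}$. If $N'>N^{1+\gamma}$, the coefficient has frequency $\sim N'$. We estimate the product in $L^1$, use Bernstein's inequality, and obtain $N'^2(N/N')^{n/2}e_{N'}$. Both are negligible, since $\gamma n\geq100$.

For the remaining $N'$ we may replace $u$ by $S_{\leq N^{1+3\gamma}}u$ in $\cP$. The cost is $N^{(1+3\gamma)(2-s)}N^{(1+\gamma)(n/2+2)}e_{N'}$, which is negligible. Now expand the coefficients to first order about $u^\flat$. Apart from cubic terms, we get terms $b(t,u^\flat)\pa^iu_M\,\pa^jv_{N'}$ with $M>K$ and $i+j\leq2$. By (F1) these form $\mathcal B$.

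{\it Case} (N). Put $u^\sharp=u-u^\flat$ and expand $0=\cN(u^\flat+u^\sharp)$ to a high order $J$. Since $\|u^\sharp\|_{L^\infty}\lesssim N^{-\sigma}$, the remainder is negligible relative to $e_N$ when $J$ is large. The terms $\Pi\cN(u^\flat)$ and $\Pi\cP_Nu^\flat$ are negligible, because the functions to which $\Pi$ is applied are smooth at scale $K^{-1}$. So the terms of order zero and one give $\Pi\cP_Nu$.

In the other terms, decompose each factor $u^\sharp$ dyadically, and let $N'$ be the largest frequency. We put this factor in $L^2$ and the others in $L^\infty$. If $N'\ll N$, then $\Pi$ of the term is negligible. If $N'>N^{1+\gamma}$, the term is negligible because $N'^2e_{N'}\leq N^2(N/N')^{s-5}e_N$. Otherwise $e_{N'}\lesssim e_N$, and the term is either cubic or of the form $b(t,u^\flat)\pa^iu_M\,\pa^ju_{N'}$ with $K<M\leq N'$. This proves (\ref{eq:para}).

The functions $\mathcal B$, $[\cP_N,S_N]v$ and $(\cP_N-\Box^N)v_N$ have $L^2$ norm $\lap N^2c_N(t)e_N$ at time $t$. Together with Bernstein's inequality in $t$ for $S_Nf$ and $\mathcal F$, this gives (\ref{eq:mod}).

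Finally, take $e_N=\epsilon N^{-s}$ in case (N). Apart from terms of $E$-norm $O(N^{-s-2})$, each term of $\Box^Nu_N$ found above is bounded pointwise by $N^{2+O(\kappa)}c_N(t)$ times an average, at scale $N^{-1}$, of translates of some $|u_{N'}|$ with $N\lesssim N'\leq N^{1+\gamma}$. By (\ref{eq:c3}), the same holds for $(\Box_p-\Box^N)u_N$, up to a power of $W_p$. Since $R_N\leq N'^{2\nu-1}$, we have $N^{d/2}\|u_{N'}\|_p\lesssim a_{N'}(p^0)\lesssim c_N(p^0)$. This is (H3).
\end{proof}

\subsection{Division by the resonance function}

The next lemma is where the dimension replaces the null condition.

\begin{lem}[Division]\label{lem:div}
Let $u$ be admissible, and let $v$ have frequency $\sim N$. Let $M$ be large, with $M\leq N^{1+5\gamma}$. Let $|z|\leq R_M$, $|p^0|\leq3$ and $c=c_M(p^0)$. Then
\[
\chi_p^2\,u_M(\cdot+z)\,v=[\Box_p,B]v+r,\qquad
\|W_p^Ar\|_{L^2}\lap c\,\big(c\|v\|_p+N^{-2}\|\Box_pv\|_p\big).
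\]
The operator $B$ is $cM^{O(\kappa)}(MN)^{-1}$ times an average of operators $v\mapsto\phi\,v(\cdot+y)$, where
\begin{equation}\label{eq:bump}
|y|\leq M^{\nu/2}/N,\qquad|\pa^j\phi|\lesssim M^jW_p^{-A}\quad(j\leq2).
\end{equation}
\end{lem}

\begin{proof}
Let $U=\chi_pu_M(\cdot+z)$ and $G(\xi,\eta)=g_p^{\alpha\beta}\xi_\alpha\eta_\beta$. Then $\widehat U$ is supported in $|\eta|\sim M$, and $\|\widehat U\|_{L^1}\lesssim M^{d/2}\|U\|_{L^2}\lesssim c$. Up to a constant, the left side is
\[
\chi_p\int\widehat U(\eta)e^{i\eta x}v\,d\eta .
\]

{\it Frequencies $\eta$ off the cone.} Consider the set $|G(\eta,\eta)|>M^{2-\nu/2}$. Multiplication by $\chi_p$ moves frequencies by at most $M^{1-\nu}$. So on this set $\widehat U$ does not change if we replace $u_M$ by $m(D)u_M$, where $m$ is a smooth cut-off to $|\eta|\sim M$, $|G(\eta,\eta)|>\frac12M^{2-\nu/2}$. Write $m(D)u_M=-(m/G)(D)\Box_pu_M$. By (F2), (H3) and the Cauchy--Schwarz inequality, the $L^1$ norm of $\widehat U$ on this set is $\lap c^2$. We put this part in $r$. From now on $|G(\eta,\eta)|\leq M^{2-\nu/2}$.

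{\it The resonant part.} Take $\psi\in C_0^\infty(\R)$ equal to one on $[-1,1]$, and let
\[
\psi_\eta(\xi)=\psi\big(G(\xi,\eta)/(M^{1-\nu/4}N)\big).
\]
We show that the part with $\psi_\eta(D)v$ in place of $v$ belongs to $r$. Split $v$ smoothly into a part with $|G(\xi,\xi)|\gtrsim M^{-\nu/2}N^2$ and a part with $|G(\xi,\xi)|\lesssim M^{-\nu/2}N^2$. All these cut-offs satisfy the hypothesis of (F2), since $N\geq M^{1-5\gamma}$. The first part contributes $\lap cN^{-2}\|\Box_pv\|_p$.

In the second part, $\xi$ and $\eta$ are both nearly null and are nearly orthogonal for $G$. So the angle between $\eta$ and $\pm\xi$ is $\lesssim M^{-\nu/8}$. For fixed $\xi$, the integral of $|\widehat U|$ over these $\eta$ is
\[
\lesssim(M^{-\nu n/8}M^d)^{1/2}\|U\|_{L^2}\lesssim M^{-\nu n/16}c .
\]
For fixed $\xi+\eta$ the integral is $\lesssim c$. By Schur's test the operator has norm $\lesssim M^{-\nu n/32}c\leq M^{-10}c$ on $L^2$. The weights are inserted as in (F2), because derivatives in $\xi$ do not enlarge the support of the symbol.

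{\it The non-resonant part.} Let $\pi$ be a bump function at scale $N$ which equals one on the support of $\widehat v$. For each $\eta$ define an operator $B_\eta$ by the symbol
\[
-(2\pi)^{-d}\int\widehat{\chi_p}(\eta')\,e^{i(\eta+\eta')x}\,
\frac{(1-\psi_\eta(\xi))\,\pi(\xi)}{G(\xi+\eta+\eta',\xi+\eta+\eta')-G(\xi,\xi)}\,d\eta' .
\]
Then $[\Box_p,B_\eta]v=\chi_pe^{i\eta x}(1-\psi_\eta(D))v$. The denominator equals
\[
2G(\xi,\eta)+O(M^{1-\nu}N+M^{2-\nu/2}),
\]
and the error is much smaller than $M^{1-\nu/4}N$.

Use $\xi_1=G(\xi,\eta)/M$ as one of $d$ linear coordinates, and decompose dyadically in $\lambda\sim|\xi_1|\geq M^{-\nu/4}N$. Each piece of the quotient is $(M\lambda)^{-1}$ times a bump function. It is adapted to the scale $\lambda$ in $\xi_1$ and to the scale $N$ in the other coordinates, and it is smooth at scale $R_M^{-1}$ in $\eta'$. Fourier inversion in $\xi$ therefore gives
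\[
B_\eta v=\int k(y)\,\phi_y\,v(\cdot+y)\,dy,\qquad\int|k(y)|\la M^{-\nu/4}Ny\ra^Ady\lesssim\frac{M^{\nu/4}}{MN},
\]
where each $\phi_y$ is as in (\ref{eq:bump}). The part with $|y|>M^{\nu/2}/N$ is negligible and goes into $r$. Integrating the rest against $\widehat U(\eta)\,d\eta$ gives $B$.
\end{proof}

\begin{lem}[Removal of the balanced terms]\label{lem:nf}
Let $u$ be admissible, and assume {\rm(L)} or {\rm(N)}. For large $N$ there is a function $\tilde v^N$ such that
\begin{gather*}
\|\pa^j\tilde v^N(t)\|_{L^2}\lap N^jc_N(t)e_N\quad(j\leq2),\\
\big\|\Pi\big(\cP_N(v-\tilde v^N)-f\big)\big\|_{L^1L^2}\lap N^{1-\sigma}e_N .
\end{gather*}
It is negligible and rapidly decaying for $|t|\geq3$.
\end{lem}

\begin{proof}
Consider one expression $a\,u_M(\cdot+z)v'$ in $\mathcal B$, where $v'=v_{N'}(\cdot+y)$. Here $c_M\lap c_N$. Insert $\sum\chi_p^2=1$ and replace $a$ by $a(p)$ in the $p$-th term. The error is cubic. Lemma \ref{lem:div} then gives $\sum_pa(p)([\Box_p,B_p]v'+r_p)$, and
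\[
[\Box_p,B_p]v'=\cP_NB_pv'+(\Box_p-\cP_N)B_pv'-B_p\Box_pv' .
\]
By (\ref{eq:c2}) and (\ref{eq:c3}), the last two terms and $r_p$, multiplied by $W_p^A$, have $L^2$ norm $\lap c_M(p^0)\rho_p$, where
\[
\rho_p=c_M(p^0)\|v_{N'}\|_p+N^{-2}\|\Box^{N'}v_{N'}\|_p .
\]
By (\ref{eq:c1}) and (\ref{eq:mod}), $(\sum\rho_p^2)^{1/2}\lap N^{-1/2}e_N$. So, by the Cauchy--Schwarz inequality in $t$, the sum of these terms has $L^1L^2$ norm $\lap\|c_M\|_{L^2}N^{-1/2}e_N\lap N^{-1-\sigma}e_N$.

Let $\tilde v^N$ be the result of replacing each expression in $\mathcal B$ by $\sum_pa(p)B_pv'$. The second bound follows from (\ref{eq:para}), and the first from (\ref{eq:bump}) and (F3).
\end{proof}

\section{Energy Estimates}\label{sec:energy}

Throughout this section $u$ is admissible and $L$ is a large number. Implicit constants do not depend on $L$.

\subsection{A trilinear estimate}

The terms with $M\leq N^{1-\kappa}$ cannot be removed by a small correction of $v$. We estimate their effect on bilinear quantities instead.

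\begin{defn}[Closed families]
A set $\cV$ of smooth functions is a {\it closed family at level $L$} if each $v\in\cV$ has frequency $\sim N=N(v)\geq L$, satisfies $\|v\|_E\leq1$, and solves
\begin{equation}\label{eq:fam}
\Box^Nv=f_v+N\sum_{L\leq M\leq N^{1-\kappa}}M^{1+O(\kappa)}\mathcal M_M,\qquad\|f_v\|_{L^1L^2}\lesssim L^{O(\kappa)}N .
\end{equation}
Here $\mathcal M_M$ is a sum of $M$-terms of reach $M^{\kappa/4}/N$ in boundedly many members $v'\in\cV$ with $N(v')\sim N$.
\end{defn}

The function $\Box^Nv$ has frequency $\lesssim N$, up to a negligible error. So (\ref{eq:c1}) and Bernstein's inequality in $t$ give
\begin{equation}\label{eq:mod2}
\|\Box^Nv\|_{L^2L^2}\lesssim L^{O(\kappa)}N^{3/2}.
\end{equation}
For $v,w\in\cV$, $L\leq M\leq\min(N(v),N(w))^{1-\kappa/2}$ and $|p^0|\leq\frac52$, put
\[
t_M(p;v,w)=\sup\Big|\int\chi_p^2\,u_M(x+z)\,v(x+y)\,\overline{w(x+y')}\,dx\Big| .
\]
The supremum is over all components and over
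\[
|z|\leq R_M,\qquad|y|\leq M^{\kappa/2}/N(v),\qquad|y'|\leq M^{\kappa/2}/N(w).
\]
These bounds on $y$ and $y'$ are at most $M^{-1}$. By the frequency supports, $t_M=0$ unless $N(v)\sim N(w)$.

\begin{lem}[Trilinear estimate]\label{lem:tri}
For a closed family at a sufficiently large level $L$,
\[
Z:=\sup_{v,w\in\cV}\ \sum_MM^{1+\sigma/2}\sum_pt_M(p;v,w)\lesssim L^{-\sigma/4}.
\]
\end{lem}

\begin{proof}
Since $\sum_pt_M\lesssim\|u_M\|_{L^\infty}$ and $u$ is smooth, $Z$ is finite. We shall prove that
\begin{equation}\label{eq:goal}
\sum_pt_M(p;v,w)\lap M^{-1-\sigma}(1+Z).
\end{equation}
This gives $Z\lesssim L^{-\sigma/4}(1+Z)$, and hence the lemma.

Let $N\sim N(v)\sim N(w)$ and $c_p=c_M(p^0)$. For each $p$ choose $z,y,y'$, and apply Lemma \ref{lem:div} to $v(\cdot+y)$. By (\ref{eq:c2}) and (\ref{eq:c3}),
\[
\|\Box_pv\|_p\lap\|\Box^{N(v)}v\|_p+N^2c_p\|v\|_p .
\]
So, by (\ref{eq:mod2}), the remainders $r$ contribute in total
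\[
\lap\|c_M\|_{L^2}^2+N^{-1/2}\|c_M\|_{L^2}\lap M^{-1-\sigma}.
\]
It remains to estimate
\begin{equation}\label{eq:J}
\sum_p\frac{c_p}{MN}\sup|J_p|,\qquad J_p=\big\la[\Box_p,\phi]\tilde v,\tilde w\big\ra_{L^2(\R^d)} .
\end{equation}
Here $\phi$ is as in (\ref{eq:bump}), $\tilde v=v(\cdot+y)$ and $\tilde w=w(\cdot+y')$, with $|y|,|y'|\lesssim M^{\kappa/2}/N$.

Let $G_1$ be the coefficient matrix of $\Box^{N(v)}$ translated by $y$, and let $G_2$ be that of $\Box^{N(w)}$ translated by $y'$. Put $\Box_i=\pa\,G_i\,\pa$. Integration by parts gives
\[
J_p=\int g_p(d\tilde v,d\phi)\,\overline{\tilde w}-g_p(d\phi,d\overline{\tilde w})\,\tilde v .
\]
We replace $g_p$ by $G_1$ in the first term and by $G_2$ in the second, using (\ref{eq:c3}), and integrate by parts again:
\begin{equation}\label{eq:transport}
\begin{split}
J_p={}&O\big(M^{1+O(\kappa)}Nc_p\|v\|_p\|w\|_p\big)-\int\phi\,(G_1-G_2)(d\tilde v,d\overline{\tilde w})\\
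&-\int\phi\,\big((\Box_1\tilde v)\,\overline{\tilde w}-\tilde v\,\overline{\Box_2\tilde w}\big).
\end{split}
\end{equation}
The first term contributes $\lap\|c_M\|_{L^2}^2$ to (\ref{eq:J}). In the last integral we insert (\ref{eq:fam}). By (F3), the sources $f_v$ and $f_w$ contribute $\lap M^{-1}\|c_M\|_{L^\infty}$. Both bounds are $\lap M^{-1-\sigma}$.

The difference $G_1-G_2$ has two parts. The first comes from the translation by $y-y'$. By the mean value theorem, it is $|y-y'|$ times an average of translates of $\pa[g(t,u^\flat)]$. The second comes from the different truncations, and it involves only $u_{M'}$ with $M'\sim N^{1-\kappa}$. For these $M'$ we have $N=M'^{1+O(\kappa)}$. We also write $d\tilde v$ and $d\tilde w$ as averages of translates, by (F1).

The explicit dependence on $t$ and the frequencies $M'\leq M^{1+\kappa}$ are bounded directly by (\ref{eq:c2}). They have the size of the first term of (\ref{eq:transport}). So do the tails discarded in (F1). What is left of the two integrals is a sum, over $M^{1+\kappa}<M'\lesssim N^{1-\kappa}$, of averages of
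\begin{equation}\label{eq:child}
NM'^{1+O(\kappa)}\int\phi\,a\,u_{M'}(x+z)\,v'(x+y)\,\overline{w'(x+y')}\,dx .
\end{equation}
Here $a$ is slow, and $(v',w')$ runs over boundedly many pairs in $\cV$ which do not depend on $p$. The new translations $y,y'$ have length $\lesssim(M^{\kappa/2}+M'^{\kappa/4})/N$. Since $M'>M^{1+\kappa}$ and $L$ is large, they and $z$ are allowed in the definition of $t_{M'}$.

Insert the partition $\sum\chi_{p'}^2=1$ at scale $M'$ in (\ref{eq:child}), and replace $\phi a$ by its value at $p'$. By (\ref{eq:bump}) and (\ref{eq:slow}), the error in $\phi a$ is
\[
\lesssim M'^{O(\kappa)}W_p^{-A}\big(MR_{M'}+o_{M'}(t)\big).
\]
By (\ref{eq:c2}) and (F3), its contribution to (\ref{eq:J}) is at most
\[
\sum_{M'>M}M'^{O(\kappa)}\Big(\int c_Mc_{M'}\,dt+\frac{\|c_M\|_{L^\infty}}M\,M'\!\int o_{M'}c_{M'}\,dt\Big)\lap M^{-1-\sigma}.
\]
The main term is bounded by $NM'^{1+O(\kappa)}\sum_{p'}W_p(p')^{-A}t_{M'}(p';v',w')$. Since $\sum_pW_p(p')^{-A}\lesssim1$, its contribution to (\ref{eq:J}) is
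\[
\lesssim\frac{\|c_M\|_{L^\infty}}M\sum_{(v',w')}\sum_{M'}M'^{1+O(\kappa)}\sum_{p'}t_{M'}(p';v',w')\lesssim M^{-1-\sigma}Z .
\]
This proves (\ref{eq:goal}).
\end{proof}

Put $\lambda_L(t)=\min(\epsilon L,Lc_L(t))$ for $|t|\leq3$, and $\lambda_L(t)=0$ otherwise. This function bounds the derivatives of the coefficients which come from the frequencies $M<L$ and from the explicit dependence on $t$. By (\ref{eq:c1}),
\begin{equation}\label{eq:lambda}
\int_\R\lambda_L\lesssim\epsilon L,\qquad\qquad\int_I\lambda_L\lesssim L^{-\sigma+O(\kappa)}\quad\text{if }|I|\lesssim L^{-1}.
\end{equation}

\begin{lem}[Energy inequality]\label{lem:en}
Let $v$ belong to a closed family at level $L$, and let $N=N(v)$. If $t_1,t_2$ lie in an interval $I$, then
\[
\|\pa v(t_2)\|_{L^2}^2\lesssim\|\pa v(t_1)\|_{L^2}^2+N^2\Big(L^{-\sigma/4}+\int_I\lambda_L\Big)+N\|f_v\|_{L^1(I,L^2)} .
\]
\end{lem}

\begin{proof}
Let $G=g(t,u^\flat)$. The energy $\int(-G^{00}|\pa_tv|^2+G^{ab}\pa_av\,\pa_b\bar v)\,dx'$ is equivalent to $\|\pa v\|_{L^2}^2$. Its derivative is $-2\,{\rm Re}\int\Box^Nv\,\pa_t\bar v$, plus terms of the form $\int\pa G\,\pa v\,\pa\bar v$.

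The source $f_v$ and the frequencies $M<L$ give the last two terms of the claim. By (F1), the rest is a sum over $M\geq L$ of averages of
\[
N^2M^{1+O(\kappa)}\int a\,u_M(x+z)\,v'(x+y)\,\overline{v(x+y')}\,dx,
\]
where the slow coefficient $a$ includes the characteristic function of the time interval. Insert $\sum\chi_p^2=1$ and freeze $a$. By (\ref{eq:slow}), the integral is at most $\sum_pt_M(p;v',v)+M^{-1-\sigma+O(\kappa)}$, up to a constant. Now apply Lemma \ref{lem:tri}.
\end{proof}

\subsection{Estimates for the linear and nonlinear equations}

Closed families arise by applying Fourier multipliers to a solution.

\begin{lem}[Commutators]\label{lem:comm}
Let $N\geq L$ and $L^{-\kappa/10}\leq\theta\leq1$. Let $\Pi$ be a bump multiplier at scale $\theta N$ supported in $|\xi|\sim N$, and let $v$ have frequency $\sim N$. Then $\theta[\cP_N,\Pi]v$ and $(\cP_N-\Box^N)v$ have the form
\[
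f+N\sum_{L\leq M\leq N^{1-\kappa}}M\mathcal M_M,\qquad\|f\|_{L^1(I,L^2)}\lesssim N\Big(L^{-\sigma}+\int_I\lambda_L\Big)\|v\|_E ,
\]
for every interval $I$. Here $\mathcal M_M$ is an $M$-term in $v$ of reach $M^{\kappa/4}/N$.
\end{lem}

\begin{proof}
Write $\Pi$ as an average of translations by (F1). The principal part of the commutator is an average of
\[
\big(G(x)-G(x+y)\big)\pa^2v(x+y),\qquad G=g(t,u^\flat).
\]
The difference is $-\int_0^1y\cdot\pa G(x+ry)\,dr$, and the mean length of $y$ is $\lesssim(\theta N)^{-1}$. For the lower order terms we treat the two halves of the commutator separately.

Now decompose $\pa u^\flat$ and $\pa^2u^\flat$ dyadically, and use (F1) again. The frequencies $M\geq L$ give the $M$-terms, with tails of size $NM^{-A}$. The frequencies $M<L$, the coefficients $b_0,b_2$ and the explicit derivatives in $t$ are bounded by $N\lambda_L$. The term $b_4\,\pa u^\flat\pa u^\flat$ is $\lesssim N^2c_N(t)^2$, whose integral is $\lesssim N^{1-\sigma}$.
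\end{proof}

Let $\Delta_N$ be the Littlewood--Paley projections in the space variables. A sequence $e^0_N$ {\it majorizes the data} if $\|\Delta_Nv(0)\|_{L^2}+N^{-1}\|\Delta_N\pa_tv(0)\|_{L^2}\leq e_N^0$ for all $N$.

\begin{prop}[Energy estimates]\label{prop:en}
Let $u$ be admissible, with $\epsilon$ small.
\begin{itemize}
\item[{\rm(a)}] Let $f$ be smooth and rapidly decaying in $t$, and let $v$ be the solution of $\cP v=f$ which tends to zero as $t\to+\infty$. If $\|\la t\ra S_Nf\|_{L^1L^2}\leq Ne^0_N$, where $e^0$ varies as in {\rm(L)}, then $\|v\|_{(N)}\lesssim e^0_N$.
\item[{\rm(b)}] If $\cP v=0$, then $\|v[t]\|_{H^6\times H^5}\lesssim\|v[0]\|_{H^6\times H^5}$ for $|t|\leq1$.
\item[{\rm(c)}] Let $u$ solve (\ref{eq:N}). If $e^0$ majorizes its data and varies as in {\rm(N)}, then $\|u\|_{(N)}\lesssim e_N^0$.
\end{itemize}
\end{prop}

\begin{proof}
In (b), let $e^0$ be the least majorant of the data for which $N^6e^0_N$ changes by at most a factor $2$ at each step. In (c), put $v=u$. In all cases it suffices to bound
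\[
\Lambda=\max\big(1,\sup_N\|v\|_{(N)}/e_N^0\big),
\]
which is finite because $v$ is smooth. Put $e=\Lambda e^0$, so that (L) or (N) holds. We denote by $\eta$ any quantity which can be made small by taking first $L$ large and then $\epsilon$ small.

We begin with an initial bound. In (a), $\pa v_N(t)\to0$ as $t\to+\infty$. In (b) and (c) we claim that
\begin{equation}\label{eq:init}
\|v_N(0)\|_{L^2}+N^{-1}\|\pa v_N(0)\|_{L^2}\lesssim e^0_N+\eta e_N .
\end{equation}
We have $\|S_{N'}\Box v\|_E\leq\eta N'^2e_{N'}$. This follows from (\ref{eq:mod}) for $N'>L$, and from (H1) for $N'\leq L$. Write $v$ as the free wave with the same data, plus the solutions $v^{N'}$ of $\Box v^{N'}=S_{N'}\Box v$ with zero data. The free wave contributes $e^0_N$. The function $v^{N'}$ has space-time frequency $\lesssim N'$, so only $N'\gtrsim N$ contribute. Moreover $\|\pa^jv^{N'}(t)\|_{L^2}\lesssim|t|^{2-j}\eta N'^2e_{N'}$ for $j=0,1$. Since $e_{N'}\lesssim(N/N')^3e_N$, summation gives (\ref{eq:init}).

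For $N\leq L$, the flat energy estimate and (H1) now give $\|v\|_{(N)}\lesssim e_N^0+\eta e_N$.

For $N>L$ put $\hat v_N=S_N(v-\tilde v^N)$, with $\tilde v^N$ from Lemma \ref{lem:nf}. Then $\|\hat v_N-v_N\|_E\leq\eta e_N$, and
\[
\cP_N\hat v_N=[\cP_N,S_N](v-\tilde v^N)+S_N\cP_N(v-\tilde v^N).
\]
The last term has $L^1L^2$ norm $\lesssim N(e^0_N+\eta e_N)$. In the commutator we may replace $v-\tilde v^N$ by the sum of the $\hat v_{N'}$ over $N'\sim N$, where $\hat v_{N'}=v_{N'}$ if $N'\leq L$. The error has $L^2$ norm $\lap N^2c_N(t)^2e_N$. No $M$-terms occur unless $N^{1-\kappa}\geq L$, and then all these $N'$ exceed $L$.

So, by Lemma \ref{lem:comm} and (\ref{eq:lambda}), the functions $\hat v_N/(2e_N)$, $N>L$, form a closed family at level $L$. Their sources have norm $\lesssim N(\Lambda^{-1}+\eta)$. Lemma \ref{lem:en}, the initial bound and the inequality $N\|v_N\|_E\lesssim\|\pa v_N\|_E$ give
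\[
\|v_N\|_E\lesssim e_N^0+(\Lambda^{-1/2}+\eta)e_N .
\]
Hence $\Lambda\lesssim1+\Lambda^{1/2}+\eta\Lambda$, and $\Lambda\lesssim1$. For (b), observe finally that $\Delta_Nv$ involves only the $v_{N'}$ with $N'\gtrsim N$.
\end{proof}

\section{The Dispersive Estimate}\label{sec:disp}

Let $u$ be a solution of (\ref{eq:N}) which satisfies (H1) and (H2). By Lemma \ref{lem:para} it is admissible. Our aim is to improve (H2). Fix a large $N$, and put
\[
L=N^\kappa,\qquad\theta=N^{-\kappa^2/10},\qquad\rho=\theta^{1/2},\qquad R'=N^{2\nu-1}.
\]
Let $I\subset[-5,5]$ be an interval of length $L^{-1}$, and let $kI$ denote its concentric dilates.

Let $\cQ$ be the formal adjoint of $D\cN(u^\flat)$, and let $\cQ^{-1}f$ be the solution which tends to zero as $t\to+\infty$. The truncation $u^\flat$ is admissible. So Proposition \ref{prop:en}(a) gives, for $|t|\leq10$,
\begin{equation}\label{eq:Q}
\begin{aligned}
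\|\cQ^{-1}f(t)\|_{L^2}&\lesssim\|\la t\ra f\|_{L^1L^2},\\
\|\pa^j\cQ^{-1}f(t)\|_{L^2}&\lesssim N^{j-1}\|\la t\ra f\|_{L^1L^2}\quad(j\leq2)\quad\text{if $f$ has frequency}\sim N .
\end{aligned}
\end{equation}
Since $\cQ$ is a differential operator, $\cQ^{-1}f(t)$ depends only on the values of $f$ at later times, and the speed of propagation is finite.

In the next two lemmas, $\tilde h$ has unit $L^2$ norm and is supported in the ball of radius $R'$ about a point $p$ with $p^0\in I$. We take $|\zeta|\sim N$ and a bump multiplier $\Pi_\zeta$ at scale $\theta N$ supported in $|\xi-\zeta|\leq\theta N$. We put $w=\cQ^{-1}\Pi_\zeta\tilde h$.

\subsection{Localization in frequency and in space}

\begin{lem}[Frequency localization]\label{lem:freq}
Let $\Pi$ be a bump multiplier which equals one on $|\xi-\zeta|\leq3\theta N$ and is supported in $|\xi-\zeta|\leq4\theta N$. Then $(1-\Pi)w=O(N^{-A})$ in $L^\infty(10I,L^2)$.
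\end{lem}

\begin{proof}
Let $J$ be a large integer. Choose bump multipliers $\Pi_1,\dots,\Pi_J$ supported in the shell $2\theta N\leq|\xi-\zeta|\leq5\theta N$. We require that $\Pi_1=1$ near the support of $\nabla\Pi$, and that $\Pi_{k+1}=1$ near the support of $\Pi_k$. Here ``near'' means within a fixed multiple of $\theta N$. Choose also cut-offs $\omega_1,\dots,\omega_J$ in time, supported in $30I$ and nested in the same way at scale $L^{-1}$. Let $\omega_k=1$ on an interval $I_k\supset20I$.

Put $v_k=\omega_k\Pi_kw$. It has frequency $\sim N$ up to $O(N^{-A})$, and we discard this error. The coefficients of $\cQ$ have frequency much smaller than $\theta N$, and $\Pi_k\Pi_\zeta=0$. So for $k<J$,
\begin{equation}\label{eq:vk}
\cQ v_k=\omega_k[\cQ,\Pi_k]v_{k+1}+[\cQ,\omega_k]\Pi_kv_{k+1}+O(N^{-A}).
\end{equation}
Let
\[
\mathcal E=N^2+\max_kL^{\kappa(J-k)}\|v_k\|_E .
\]
We claim that the functions $L^{\kappa(J-k)}v_k/\mathcal E$ form a closed family at level $L$. For $k<J$ this follows from (\ref{eq:vk}), Lemma \ref{lem:comm} and (\ref{eq:lambda}), since $\theta^{-1}L^\kappa=L^{O(\kappa)}$. The second term of (\ref{eq:vk}) is put in the source. For $k=J$ we put everything in the source, using $\|\Box^Nv_J\|_{L^1L^2}\lesssim N^2$.

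On $I_k$ the second term of (\ref{eq:vk}) vanishes, so the normalized sources have $L^1(I_k,L^2)$ norm $\lesssim NL^{-\sigma/2}$. At the right end of $I_k$, the function $v_k$ is $O(N^{-A})$. Lemma \ref{lem:en} gives
\[
N^{-1}\|\pa v_k\|_{L^\infty(I_k,L^2)}\lesssim L^{-\sigma/8}L^{-\kappa(J-k)}\mathcal E .
\]
Since $v_{k-1}=\omega_{k-1}\Pi_{k-1}v_k+O(N^{-A})$, the same bound holds for $\|v_{k-1}\|_E$. Also $\|v_J\|_E\lesssim1$. Therefore $\mathcal E\lesssim N^2+L^{\kappa-\sigma/8}\mathcal E$, and so $\mathcal E\lesssim N^2$.

As $J$ is arbitrary, $\Pi_1w=O(N^{-A})$ on $20I$. Finally,
\[
\cQ(1-\Pi)w=-[\cQ,\Pi]\Pi_1w+O(N^{-A}),
\]
and (\ref{eq:Q}) completes the proof.
\end{proof}

\begin{lem}[Localization in a tube]\label{lem:tube}
Let $N^{\kappa-1}\leq\tau\leq L^{-1}$ and $V^\alpha=g_p^{\alpha\beta}\zeta_\beta$. For $t\in8I$ with $|t-p^0|\leq10\tau$, the function $w(t)$ is $O(N^{-A})$ in $L^2$ outside the tube
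\[
|x-p|\lesssim\tau,\qquad{\rm dist}(x,\,p+\R V)\leq2\rho\tau .
\]
\end{lem}

\begin{proof}
Up to $O(N^{-A})$, the source is supported in the ball of radius $\frac12\rho\tau$ about $p$. Finite speed of propagation gives the first condition. In the region $|x-p|\lesssim\tau$ we have $|g(t,u^\flat)-g_p|\lesssim\tau^\sigma\leq\theta$, by (H1).

Let $\phi_1,\dots,\phi_J$ be functions of the distance to the line $p+\R V$, smooth at scale $\rho\tau$. We require that they vanish at distance $\leq\rho\tau$, that $\phi_1=1$ at distance $\geq2\rho\tau$, and that $\phi_{k+1}=1$ near the support of $\phi_k$. Then $\cQ(\phi_kw)=[\cQ,\phi_k]w+O(N^{-A})$.

We have $g_p(d\phi_k,\zeta)=V\cdot d\phi_k=0$. By Lemma \ref{lem:freq}, $(\pa-i\zeta)w$ is $\theta N$ times an average of translates of $w$ at scale $(\theta N)^{-1}$, which is much smaller than $\rho\tau$. So the commutator is bounded in $L^2$ by
\[
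\Big(\frac{\theta N}{\rho\tau}+\frac1{(\rho\tau)^2}+\frac{N^{1-\kappa}}{\rho\tau}\Big)\lesssim\frac{\rho N}\tau
\]
times the norm of $\phi_{k+1}w$ at nearby times, plus $O(N^{-A})$. It has frequency $\sim N$, up to $O(N^{-A})$.

Take nested time intervals $T_k\subset10I$, of length $O(\tau)$ and with gaps $\gtrsim\tau$, which contain the times in question. Then (\ref{eq:Q}) gives
\[
\|\phi_kw\|_{L^\infty(T_k,L^2)}\lesssim\rho\,\|\phi_{k+1}w\|_{L^\infty(T_{k+1},L^2)}+O(N^{-A}).
\]
We iterate this $J$ times, with $J$ large.
\end{proof}

\subsection{Almost orthogonality}

\begin{prop}[Dispersive estimate]\label{prop:disp}
If $u$ solves (\ref{eq:N}) and satisfies {\rm(H1)} and {\rm(H2)}, then $\|a_N\|_{L^2(-4,4)}\lesssim\epsilon N^{-\frac12-\sigma}$ for all $N\geq2$.
\end{prop}

\begin{proof}
For bounded $N$ this follows from (H1). Let $N$ be large. For each $j$ with $jR'\in I$, take any ball $Q_j$ of radius $R'$ whose center $p_j$ lies at time $jR'$. Let $\tilde h_j\in L^2$ be supported in $Q_j$, and put $h_j=S_N\tilde h_j$ and $w_j=\cQ^{-1}h_j$. We first prove that
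\begin{equation}\label{eq:orth}
\Big\|\sum_jw_j\Big\|_{L^\infty(3I,L^2)}\lap N^{-3/2}\Big(\sum_j\|\tilde h_j\|_{L^2}^2\Big)^{1/2}.
\end{equation}
Split $S_N$ into $O(\theta^{-d})$ multipliers $\Pi_\zeta$, and correspondingly $w_j=\sum_\zeta w_{j,\zeta}$. By Lemma \ref{lem:freq}, $w_j$ has frequency $\sim N$ on $10I$, up to $O(N^{-A})$.

A {\it window} is a bump function $\omega(t)$ at scale $\tau_0=N^{\kappa/2-1}$, of a fixed shape, centered in $5I$. Put
\[
[w]=\sup_\omega\tau_0^{-1/2}\|\omega w\|_{L^2(\R^d)}.
\]
Let $\mathcal S(\tau)$ be the best constant in
\[
\Big[\sum_{j\in\mathcal J}w_j\Big]\leq\mathcal S(\tau)\Big(\sum_{j\in\mathcal J}\|\tilde h_j\|_{L^2}^2\Big)^{1/2},
\]
where the times $jR'$, $j\in\mathcal J$, lie in an interval of length $\tau$. By (\ref{eq:Q}), $[w_j]\lesssim N^{-1}R'^{1/2}\|\tilde h_j\|_{L^2}$. So the Cauchy--Schwarz inequality gives $\mathcal S(N^{\kappa-1})\lap N^{-3/2}$. We claim that
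\begin{equation}\label{eq:ind}
\mathcal S(\tau)\lesssim\mathcal S(\rho^{1/2}\tau)+N^{-2}\qquad\text{for }N^{\kappa-1}\leq\tau\leq L^{-1}.
\end{equation}

Take a window within distance $5\tau$ of the given interval. Take $i,j\in\mathcal J$ with $|p_i^0-p_j^0|\geq\rho^{1/2}\tau$, and normalize $\tilde h_i$ and $\tilde h_j$ in $L^2$. By Lemma \ref{lem:freq}, the product $\la\omega w_{i,\zeta},\omega w_{j,\zeta'}\ra$ is $O(N^{-A})$ unless $|\zeta-\zeta'|\lesssim\theta N$. By Lemma \ref{lem:tube}, it is $O(N^{-A})$ unless the two tubes meet. If both conditions hold, then $|g_{p_i}-g_{p_j}|\lesssim\theta$, and $p_j-p_i$ lies within $O(\rho\tau)$ of the line $\R g_{p_i}\zeta$. Since $|p_j-p_i|\geq\rho^{1/2}\tau$, this confines $\zeta$ to a double cone of angle $O(\rho^{1/2})$.

The corresponding frequencies have measure $\lesssim\rho^{n/2}N^d$, and $|\widehat{\tilde h_i}|\lesssim R'^{d/2}$. So the part of $h_i$ with these frequencies has $L^2$ norm
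\[
\lesssim\big(\rho^{n/2}(NR')^d\big)^{1/2}=N^{-5\nu n+\nu d}\leq N^{-20}.
\]
By (\ref{eq:Q}) we conclude that $\tau_0^{-1}|\la\omega w_i,\omega w_j\ra|\lesssim N^{-10}$.

Now divide $\mathcal J$ into consecutive groups of time extent $\rho^{1/2}\tau$. Groups which are not adjacent are orthogonal, up to the error just found, and there are at most $N$ indices. This gives the bound (\ref{eq:ind}) for the windows considered. On later windows the sum is $O(N^{-A})$. For earlier windows, multiply the sum by a cut-off which falls from one to zero between the distances $3\tau$ and $2\tau$ before the interval. The commutator with $\cQ$ has $L^1L^2$ norm at most $CN$ times the window norms already estimated, so (\ref{eq:Q}) applies. This proves (\ref{eq:ind}).

We use (\ref{eq:ind}) at most $40\kappa^{-2}$ times. This number does not depend on $N$, so $\mathcal S(L^{-1})\lap N^{-3/2}$. Bernstein's inequality in $t$ then gives (\ref{eq:orth}).

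Next we apply Lemma \ref{lem:nf} in case (N), with $e_N=\epsilon N^{-s}$. Put $U=u-\tilde u^N$, $h=\sum h_j$ and $w=\sum w_j$, and normalize $\sum\|\tilde h_j\|_{L^2}^2=1$. Let $\omega_I$ be a cut-off which equals one on $2I$ and is supported in $3I$. With $\cP_N=D\cN(u^\flat)$ we have
\[
\la\omega_IU,h\ra=\big\la\omega_I\cP_NU+[\cP_N,\omega_I]U,\,w\big\ra .
\]
Since $w$ has frequency $\sim N$, we may insert a multiplier $\Pi$ in front of $\cP_NU$ and of $U$ on the right. Both terms then have $L^1L^2$ norm $\lesssim Ne_N$. By (\ref{eq:orth}), the right side is $\lap N^{-1/2}e_N$. Also
\[
|\la\tilde u^N,h\ra|\lesssim\|\tilde u^N\|_{L^2L^2}\lap N^{-1/2}e_N .
\]
By duality, $\sum_j\|u_N\|_{L^2(Q_j)}^2\lap N^{-1}e_N^2$ for every choice of the balls.

We sum over the $O(N^\kappa)$ intervals $I$, and over the translates of the balls which make up the weight in $a_N$. Times outside $[-5,5]$ contribute a negligible amount. The result is
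\[
\|a_N\|_{L^2(-4,4)}^2\lap N^dR'N^{-1}e_N^2\lap\epsilon^2N^{-1-4\sigma}.\qedhere
\]
\end{proof}

\section{Local Existence for Small Data}\label{sec:local}

\begin{thm}[Small data]\label{thm:small}
Assume (\ref{eq:par}). There is $\epsilon_0>0$ such that smooth data with $\|u[0]\|_{H^s\times H^{s-1}}\leq\epsilon_0$ give a global, smooth, admissible solution of (\ref{eq:N}), with
\[
\sup_{|t|\leq1}\|u[t]\|_{H^s\times H^{s-1}}\lesssim\|u[0]\|_{H^s\times H^{s-1}} .
\]
The solution map extends to a continuous map from the ball of radius $\epsilon_0$ into $C([-1,1],H^s\times H^{s-1})$, and its values are solutions.
\end{thm}

\begin{proof}
Given the data, put
\[
e_N^0=\sum_{N'}\min\Big(\frac N{N'},\frac{N'}N\Big)^3\Big(\frac{N'}N\Big)^s\Big(\|\Delta_{N'}u(0)\|_{L^2}+\frac{\|\Delta_{N'}\pa_tu(0)\|_{L^2}}{N'}\Big).
\]
This sequence majorizes the data and varies as in (N). For $s\leq r\leq s+2$ we have $\|N^re^0_N\|_{\ell^2}\lesssim\|u[0]\|_{H^r\times H^{r-1}}$.

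Consider the set of $\lambda\in[0,1]$ for which the data $\lambda u[0]$ give a global smooth solution that satisfies (H1) and (H2). It contains $0$. For $\lambda$ in this set the solution is admissible, by Lemma \ref{lem:para}. Proposition \ref{prop:en}(c) gives $\|u\|_{(N)}\lesssim e^0_N$. In particular the solution is bounded in $H^{s+2}\times H^{s+1}$ on $|t|\leq2$, uniformly in $\lambda$. By Theorem A and persistence of regularity, the set is closed.

If $\epsilon_0\ll\epsilon$, the same bound improves (H1) by a factor $2$. Proposition \ref{prop:disp} improves (H2) by a factor $2$. So the set is also open, by the continuous dependence of smooth solutions on their data. Hence it contains $\lambda=1$.

Join two smooth data in the ball by a segment. The derivative of the solution along the segment solves $D\cN(u)v=0$. By Proposition \ref{prop:en}(b), the solution map is therefore Lipschitz from $H^6\times H^5$ to $C([-1,1],H^6\times H^5)$.

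Now let smooth data converge in $H^s\times H^{s-1}$. The corresponding sequences $N^se_N^0$ converge in $\ell^2$, so the high frequency tails of the solutions are uniformly small in $H^s\times H^{s-1}$. The low frequencies converge by the Lipschitz bound. Thus the solutions converge in $C([-1,1],H^s\times H^{s-1})$, and the limit depends only on the limit of the data. This gives the continuous extension. Since $s>\frac n2$ and $s>2$, we may pass to the limit in (\ref{eq:N}).
\end{proof}

\section{Proof of the main results}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:qlw}]
Take $\sigma=\frac12C_0n^{-1/2}$. By (\ref{eq:range}) we have $\sigma\leq\frac14$, and (\ref{eq:par}) holds. For each $\bar u\in\mathcal K\cup\{0\}$, a linear change of coordinates which preserves the hyperplanes $t={\rm const}$ brings $g(\bar u)$ to $\m$. The resulting nonlinearities form a bounded family. So Theorem \ref{thm:small} applies to perturbations of each constant $\bar u$, with uniform constants. We localize the problem in two ways.

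For large $j$, consider the data
\[
\big((\psi_ju(0))(2^j\,\cdot),\ 2^j(\psi_j\pa_tu(0))(2^j\,\cdot)\big).
\]
By (\ref{eq:weighted}), their $H^s\times H^{s-1}$ norm is $2^{-(n/2+\delta)j}d_j$, where $\|d_j\|_{\ell^2}\lesssim\|u[0]\|_{X_{s,\delta}}$. Since $\delta>-\frac n2$, this is below $\epsilon_0$ for $j\geq j_0(B)$. We solve by Theorem \ref{thm:small} and undo the scaling. By finite speed of propagation, we obtain a solution with the original data on $2^{j-2}\leq|x'|\leq2^{j+1}$, for $|t|\leq c2^j$.

The remaining bounded region is covered by finitely many balls of a small radius $\lambda$. For a ball with center $x_0$, and a fixed cut-off $\psi$, consider
\[
\Big(\psi\,\big(u(0,x_0+\lambda\,\cdot)-u(0,x_0)\big),\ \lambda\psi\,\pa_tu(0,x_0+\lambda\,\cdot)\Big).
\]
Since $\frac n2<s<\frac n2+1$, these data have norm $\lesssim\lambda^{s-n/2}\|u[0]\|_{X_{s,\delta}}$. This is below $\epsilon_0$ if $\lambda=\lambda(B,\mathcal K)$ is small. So we obtain a solution over each ball for $|t|\leq T=c\lambda$.

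For smooth data the local solutions agree on their overlaps, by classical uniqueness. They define a smooth solution on $[-T,T]\times\R^n$. The support of each $\psi_j$ meets boundedly many of the regions above. So the local bounds sum, with the weights (\ref{eq:weighted}), to the bound in (i).

If smooth data converge in $X_{s,\delta}$, then each local solution converges by Theorem \ref{thm:small}, and the tails of the sum over $j$ are uniformly small. Hence the solutions converge in $C([-T,T],X_{s,\delta})$. This proves (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The condition $F^\mu(0)=0$ expresses $\pa_t\g_{0\alpha}(0)$ as a linear combination of $\K$ and the first derivatives of $\h$, with coefficients which are smooth functions of $\h$. Since $s>\frac n2$ and $\delta>-\frac n2$, the full Cauchy data of $\g-\m$ lie in $X_{s,\delta}$ and depend continuously on $(\h,\K)$. Theorem \ref{thm:qlw} gives a solution of the reduced equations with all the stated properties. It remains to show that $F^\mu=0$.

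Approximate $(\h,\K)$ by smooth pairs, which need not satisfy (\ref{eq:con}). Let $\g_k$ be the corresponding smooth solutions of the reduced equations, with $F_k(0)=0$. The reduced equations state that ${\bf R}_{\alpha\beta}=\g_{\mu(\alpha}\pa_{\beta)}F^\mu$. By the contracted Bianchi identity, $F_k$ solves a homogeneous linear equation of the form (\ref{eq:P}), with $u=\g_k-\m$.

At $t=0$, the derivative $\pa_tF_k$ is a linear combination of the left sides of (\ref{eq:con}), with coefficients which are smooth functions of the metric. So it tends to zero in $H^5_{\rm loc}$. In each of the localized problems of the previous proof the solution is admissible. Proposition \ref{prop:en}(b) and finite speed of propagation therefore give $F_k\to0$ in $C([-T,T],H^6_{\rm loc})$. Hence $F^\mu=0$, and $\g$ solves (\ref{eq:vac}).
\end{proof}

\begin{thebibliography}{99}

\bibitem{AIT} A.~Ai, M.~Ifrim and D.~Tataru, The time-like minimal surface equation in Minkowski space: low regularity solutions, {\it Invent. Math.} 235 (2024).

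\bibitem{BC1} H.~Bahouri and J.-Y.~Chemin, \'Equations d'ondes quasilin\'eaires et estimations de Strichartz, {\it Amer. J. Math.} 121 (1999).

\bibitem{BC2} H.~Bahouri and J.-Y.~Chemin, Microlocal analysis, bilinear estimates and cubic quasilinear wave equation, {\it Ast\'erisque} 284 (2003).

\bibitem{EL} B.~Ettinger and H.~Lindblad, A sharp counterexample to local existence of low regularity solutions to Einstein equations in wave coordinates, {\it Ann. of Math.} 185 (2017).

\bibitem{HKM} T.~Hughes, T.~Kato and J.~Marsden, Well-posed quasi-linear second-order hyperbolic systems with applications to nonlinear elastodynamics and general relativity, {\it Arch. Rational Mech. Anal.} 63 (1977).

\bibitem{Karp} L.~Karp, On the well-posedness of the vacuum Einstein's equations, arXiv:0906.2918.

\bibitem{KR} S.~Klainerman and I.~Rodnianski, Rough solutions of the Einstein-vacuum equations, {\it Ann. of Math.} 161 (2005).

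\bibitem{KRS} S.~Klainerman, I.~Rodnianski and J.~Szeftel, The bounded $L^2$ curvature conjecture, {\it Invent. Math.} 202 (2015).

\bibitem{L} H.~Lindblad, Counterexamples to local existence for quasilinear wave equations, {\it Math. Res. Lett.} 5 (1998).

\bibitem{LM} J.~Luk and G.~Moschidis, On the non-existence of trapped surfaces under low-regularity bounds, arXiv:2204.09855.

\bibitem{RT} I.~Rodnianski and T.~Tao, Global regularity for the Maxwell--Klein--Gordon equation with small critical Sobolev norm in high dimensions, {\it Comm. Math. Phys.} 251 (2004).

\bibitem{Sh} J.~Shatah, Normal forms and quadratic nonlinear Klein--Gordon equations, {\it Comm. Pure Appl. Math.} 38 (1985).

\bibitem{ST} H.~Smith and D.~Tataru, Sharp local well-posedness results for the nonlinear wave equation, {\it Ann. of Math.} 162 (2005).

\bibitem{Tao} T.~Tao, Global regularity of wave maps I. Small critical Sobolev norm in high dimension, {\it Int. Math. Res. Not.} (2001).

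\bibitem{T5} D.~Tataru, On the equation $\Box u=|\nabla u|^2$ in $5+1$ dimensions, {\it Math. Res. Lett.} 6 (1999).

\bibitem{T3} D.~Tataru, Strichartz estimates for second order hyperbolic operators with nonsmooth coefficients III, {\it J. Amer. Math. Soc.} 15 (2002).

\bibitem{CW} C.~Wang, Sharp local well-posedness for quasilinear wave equations with spherical symmetry, arXiv:2003.13592.

\bibitem{QW} Q.~Wang, Rough solutions of Einstein vacuum equations in CMCSH gauge, arXiv:1201.0049.

\end{thebibliography}

\end{document}
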